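# A nonmetrizable compact space with a small diagonal

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that it is consistent with ZFC that there is a nonmetrizable compact Hausdorff space with a small diagonal. Hušek's 1977 metrization problem is therefore independent of ZFC. The space can be zero-dimensional or convex, and it can exist under Martin's Axiom. In another model it is hereditarily separable. The convex example is the dual ball of a Banach space of density $\omega_2$ that has an overcomplete set and is not a union of $\omega_1$ hyperplanes.

## 1. Introduction

All spaces are Hausdorff. A space $X$ has a *small diagonal* if every uncountable subset of $X^2$ disjoint from the diagonal has an uncountable subset whose closure is disjoint from the diagonal. Hušek [8] asked whether every compact space with a small diagonal is metrizable.

**Previous results.** The answer is positive:

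- for spaces of weight at most $\omega_1$ (Hušek [8]);
- for metrizably fibered spaces and hereditarily Lindelöf spaces (Gruenhage [7]);
- for weight $\omega_1$ fibered spaces (Dow and Hart [3]);
- under CH (Juhász and Szentmiklóssy [10]);
- under PFA (Dow and Pavlov [5]);
- in extensions of models of CH by "$\omega_1$-finally property K" posets, including the Cohen and random models (Dow and Hart [4]).

In the other direction, consistent countably compact, noncompact counterexamples were known [5, 7]. So was a consistent compact space that is not first countable and has no nontrivial convergent $\omega_1$-sequence (Juhász, Koszmider and Soukup [9]). The consistency of a compact counterexample remained open.

Two questions about Banach spaces are related. A subset of a Banach space $E$ is *overcomplete* [14] if it has cardinality $\operatorname{dens}E$ and each of its subsets of that cardinality is linearly dense. Koszmider [11] asked whether ZFC proves that a space with an overcomplete set has density at most $\omega_1$. Głodkowski and Koszmider [6] asked whether ZFC proves that every nonseparable Banach space is a union of $\omega_1$ hyperplanes (closed subspaces of codimension one). They showed that this would follow from a positive answer to Hušek's problem.

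**New results.** We answer all three questions negatively. Consider the following property of a compact space $X$.

> **(S)** For every $Z\subseteq X$ with $|Z|\le\omega_1$, some continuous $f:X\to\mathbb R$ is injective on $Z$.

Suppose (S) holds and $x_\alpha\ne y_\alpha$ for $\alpha<\omega_1$. Choose $f$ injective on the set of all these points, and separate $f(x_\alpha)$ from $f(y_\alpha)$ by disjoint closed rational intervals. This covers $\omega_1$ by countably many sets $A$ for which $\{x_\alpha:\alpha\in A\}$ and $\{y_\alpha:\alpha\in A\}$ have disjoint closures. So $X$ is $\sigma$-sD in the terminology of [3], and in particular it has a small diagonal.

**Theorem 1.** *If ZFC is consistent, then each of the following is consistent with* $\mathrm{ZFC}+\mathrm{MA}+\mathfrak c=\omega_2$.

*(a) The discrete space of size $\omega_2$ has a zero-dimensional compactification of weight $\omega_2$ with property (S).*

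*(b) There is a real Banach space $E$ of density $\omega_2$ with an overcomplete set. Its dual ball, in the weak\* topology, is a nonmetrizable compact space with property (S). The space $E$ is not a union of $\omega_1$ hyperplanes, and it has no quotient of density $\omega_1$.*

By [8] and [10], neither the weight nor the value of $\mathfrak c$ can be lowered. Combining Theorem 1 with [10] gives the following.

**Corollary 2.** *If ZFC is consistent, then the statement "every compact space with a small diagonal is metrizable" is independent of ZFC.*

**Theorem 3.** *It is consistent, relative to ZFC, that there is a hereditarily separable nonmetrizable compact convex space with property (S).*

These theorems also show that Questions 3.1(6), 3.1(7) and 3.2 of [3] do not have positive answers in ZFC.

**Method.** We force a triangular $\omega_2\times\omega_2$ matrix with finite conditions. A strict inequality in the definition of a condition leaves room to insert a small multiple of a given column into a new column. Averaging many such new columns recovers the given one.

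The forcing is a linear analogue of the constructions of scattered spaces by Baumgartner and Shelah [1] and Rabus [13], and it uses their $\Delta$-functions. Generic Banach spaces built from finite-dimensional conditions were studied by López-Abad and Todorčević [12]. The passage from hyperplanes to small diagonals is from [6]. Theorem 3 adapts the asymmetric amalgamation of Brech and Koszmider [2].

## 2. Preliminaries

### Δ-functions

Let $D:[\omega_2]^2\to[\omega_2]^{\le\omega}$ satisfy $D\{\xi,\xi'\}\subseteq\min(\xi,\xi')$. Call a pair of finite sets $a,b\subseteq\omega_2$ *good* if the following hold for all $\tau\in a\cap b$, $\xi\in a\setminus b$ and $\xi'\in b\setminus a$.

- **(G1)** If $\tau<\min(\xi,\xi')$, then $\tau\in D\{\xi,\xi'\}$.
- **(G2)** If $\tau<\xi'$, then $D\{\tau,\xi\}\subseteq D\{\xi,\xi'\}$. If $\tau<\xi$, then $D\{\tau,\xi'\}\subseteq D\{\xi,\xi'\}$.

The function $D$ is a *$\Delta$-function* if every uncountable family of finite subsets of $\omega_2$ contains a good pair of distinct sets.

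Baumgartner and Shelah [1] proved that such functions consistently exist. Todorčević proved that $\square_{\omega_1}$ implies their existence; see [15, Chapter 7]. In particular, there is one in $L$. Fix a $\Delta$-function $D$.

**Lemma 4.** *Every uncountable family of finite subsets of $\omega_2$ has an infinite pairwise good subfamily.*

*Proof.* Apply the Dushnik–Miller theorem $\omega_1\to(\omega_1,\omega)^2$. ∎

### Scalars

We treat both parts of Theorem 1 together. The ring $\Lambda$ is one of the following:

- $\Lambda=\mathbb Q$ with its usual absolute value, in which case we put $z=1/2$;
- $\Lambda=\mathbb Z[z]$, the polynomial ring, with $\left|\sum_l a_lz^l\right|=\sum_l|a_l|2^{-l}$.

In both cases $\Lambda$ is a countable commutative ring and $|1|=1$. For $a,b\in\Lambda$, $k\in\mathbb Z$ and $m<\omega$ we have
$$|a+b|\le|a|+|b|,\qquad |ab|\le|a||b|,\qquad |kz^ma|=|k|2^{-m}|a|.$$
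For Corollary 2 alone, the case $\Lambda=\mathbb Q$ suffices.

For a set $u$ of ordinals and $v\in\Lambda^u$, put
$$\|v\|=\sup_{\sigma\in u}|v(\sigma)|,\qquad \|v\|_{>\eta}=\sup\{|v(\sigma)|:\sigma\in u,\ \sigma>\eta\},$$
where $\sup\emptyset=0$. A *matrix on $u$* is a family of *columns* $e_\xi\in\Lambda^u$ ($\xi\in u$) such that
$$e_\xi(\xi)=1,\qquad e_\xi(\sigma)=0\quad\text{for }\sigma>\xi .$$

## 3. The forcing

A set $S\subseteq\omega_2$ is *$\sigma$-free* if all its elements exceed $\sigma$, and $\sigma\notin D\{\xi,\xi'\}$ for all distinct $\xi,\xi'\in S$.

Let $p=(e^p_\xi)_{\xi\in u_p}$ be a matrix on a finite set $u_p\subseteq\omega_2$, which we call its *domain*. For $S\subseteq u_p$, let $V_p(S)$ be the $\Lambda$-linear span of $\{e^p_\xi:\xi\in S\}$. We call $p$ a *condition* if there is $\theta\in[0,1)$ such that
$$|v(\sigma)|\le\theta\|v\|_{>\sigma}\quad\text{whenever }\sigma\in u_p,\ S\subseteq u_p\text{ is }\sigma\text{-free, and }v\in V_p(S).\tag{C}$$
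Any such $\theta$ is a *constant* for $p$.

For conditions $p$ and $q$, put $q\le p$ if:

1. $u_q\supseteq u_p$;
2. $e^q_\xi\restriction u_p=e^p_\xi$ for all $\xi\in u_p$;
3. $\|v\|=\|v\restriction u_p\|$ for all $v\in V_q(u_p)$.

This defines a partial order $\mathbb P_\Lambda$.

The singleton $\{\xi\}$ is $\sigma$-free for every $\sigma<\xi$. By (C), the maximum of $|e^p_\xi|$ is therefore not attained below $\xi$. Hence
$$\|e^p_\xi\|=1,\qquad |e^p_\xi(\sigma)|<1\quad\text{for }\sigma\ne\xi.\tag{1}$$

**Lemma 5 (adding a column).** *Let $p$ be a condition with constant $\theta$, and let $\zeta\in\omega_2\setminus u_p$. Suppose $w\in\Lambda^{u_p}$ vanishes above $\zeta$ and $\theta+2\|w\|<1$. Define a matrix $q$ on $u_p\cup\{\zeta\}$ by extending each old column by $0$ at $\zeta$, and letting $e^q_\zeta$ be $w$ extended by $1$ at $\zeta$. Then $q$ is a condition with constant $\theta+2\|w\|$, and $q\le p$.*

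*Proof.* Only (C) needs checking. Let $\sigma\in u_q$, let $S\subseteq u_q$ be $\sigma$-free, and let $v\in V_q(S)$.

If $\zeta\notin S$, then $v(\zeta)=0$. The inequality is then trivial for $\sigma=\zeta$, and otherwise follows from (C) for $p$.

Suppose $\zeta\in S$, so that $\sigma<\zeta$. Write $v=v_0+ae^q_\zeta$ with $v_0\in V_q(S\setminus\{\zeta\})$, and put $M=\|v\|_{>\sigma}$. Then $|a|=|v(\zeta)|\le M$. We have $v_0(\zeta)=0$ and $v_0=v-aw$ on $u_p$, so $\|v_0\|_{>\sigma}\le(1+\|w\|)M$. By (C) for $p$,
$$|v(\sigma)|\le\theta(1+\|w\|)M+\|w\|M\le(\theta+2\|w\|)M.\qquad∎$$

Taking $w=0$, we can add any ordinal to the domain of a condition without changing its constant.

Call a family of conditions $p_i$, with domains $u_i$, *aligned over $R$* if:

- $u_i\cap u_j=R$ whenever $i\ne j$;
- the matrices agree on $R\times R$;
- each *petal* $A_i=u_i\setminus R$ is disjoint from $D\{\tau,\tau'\}$ for all distinct $\tau,\tau'\in R$.

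Let $p_0,\dots,p_k$ be aligned over $R$, let $\theta$ be a common constant, and put $u=\bigcup_iu_i$. The common $R\times R$ submatrix is triangular with ones on the diagonal, so it is invertible over $\Lambda$. Thus each $h\in\Lambda^R$ has a unique extension $T_jh\in V_{p_j}(R)$. The linear maps $T_j$ have two properties.

**(T1)** *If $h$ vanishes at all points of $R$ that are $\ge\xi$, then $T_jh\in V_{p_j}(R\cap\xi)$.*

Indeed, if $\tau$ is the largest index with a nonzero coefficient in $T_jh$, then that coefficient equals $h(\tau)$.

**(T2)** *If $\sigma\in A_j$, then $|T_jh(\sigma)|\le\theta\|h\|_{>\sigma}$.*

We prove this by downward induction on $\sigma\in A_j$. By alignment, $S=\{\tau\in R:\tau>\sigma\}$ is $\sigma$-free. Columns with index below $\sigma$ vanish at all points $\ge\sigma$, so at those points $T_jh$ agrees with a member of $V_{p_j}(S)$. Thus (C) gives $|T_jh(\sigma)|\le\theta\|T_jh\|_{>\sigma}$. The induction hypothesis gives $\|T_jh\|_{>\sigma}=\|h\|_{>\sigma}$.

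Define linear maps $J_i:\Lambda^{u_i}\to\Lambda^u$ by
$$J_iw\restriction u_i=w,\qquad J_iw\restriction u_j=T_j(w\restriction R)\quad(j\ne i).\tag{2}$$

**Lemma 6 (amalgamation).** *Suppose $p_0,\dots,p_k$ are aligned over $R$ and their domains are pairwise good. Then*
$$e^q_\xi=J_ie^{p_i}_\xi\qquad(i\le k,\ \xi\in u_i)$$
*defines a condition $q$ on $u$ that extends every $p_i$.*

*Proof.* For $\tau\in R$ we have $T_j(e^{p_i}_\tau\restriction R)=e^{p_j}_\tau$, so $e^q_\tau$ does not depend on $i$. By (T1),
$$e^q_{\xi'}\restriction u_j\in V_{p_j}(R\cap\xi')\qquad\text{for }\xi'\in u\setminus u_j.\tag{3}$$
Hence every column vanishes above its index, and $q$ is a matrix. By (T2), $\|J_iw\|=\|w\|$. So $q\le p_i$, provided $q$ satisfies (C).

To verify (C), let $\sigma\in u$, let $S\subseteq u$ be $\sigma$-free, and let $v\in V_q(S)$.

*Case 1: $\sigma\in R$.* By (G1), $S$ meets at most one petal. So $S\subseteq u_i$ for some $i$, and we apply (C) for $p_i$ to $v\restriction u_i$.

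*Case 2: $\sigma\in A_j$.* Put
$$R'=\{\tau\in R:\sigma<\tau<\xi'\text{ for some }\xi'\in S\setminus u_j\},\qquad S'=(S\cap u_j)\cup R'.$$
Expand $v\restriction u_j$ using (3), and drop the columns with index below $\sigma$. This gives $v'\in V_{p_j}(S')$ that agrees with $v$ at all points of $u_j$ that are $\ge\sigma$.

We claim that $S'$ is $\sigma$-free. Its elements exceed $\sigma$. The requirement on pairs holds for pairs from $S$ because $S$ is $\sigma$-free, and for pairs from $R$ by alignment. Any other pair consists of some $\xi\in S\cap A_j$ and some $\tau\in R'$. Choose $\xi'\in S\setminus u_j$ with $\tau<\xi'$. By (G2),
$$D\{\tau,\xi\}\subseteq D\{\xi,\xi'\},$$
and the right side omits $\sigma$ because $\xi,\xi'\in S$. This proves the claim.

Now (C) for $p_j$ gives
$$|v(\sigma)|=|v'(\sigma)|\le\theta\|v'\|_{>\sigma}\le\theta\|v\|_{>\sigma}.\qquad∎$$

**Corollary 7.** *$\mathbb P_\Lambda$ is ccc.*

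*Proof.* Only countably many conditions have a given domain. So any uncountable set of conditions has an uncountable subset whose domains are distinct and form a $\Delta$-system with root $R$, and whose matrices agree on $R\times R$. The petals are pairwise disjoint, so all but countably many of them avoid the countable set $\bigcup_{\{\tau,\tau'\}\in[R]^2}D\{\tau,\tau'\}$. Among those conditions, two have domains that form a good pair. They are compatible by Lemma 6. ∎

## 4. The generic matrix

Let $G$ be $\mathbb P_\Lambda$-generic. Cardinals are preserved by Corollary 7. By Lemma 5, the conditions in $G$ combine into a matrix $(e_\xi)_{\xi<\omega_2}$ on $\omega_2$. This matrix satisfies (1). By the definition of the order,
$$\Bigl\|\sum_{\xi\in u_p}a_\xi e_\xi\Bigr\|=\Bigl\|\sum_{\xi\in u_p}a_\xi e^p_\xi\Bigr\|\qquad(p\in G,\ a_\xi\in\Lambda).\tag{4}$$

Let $\mathrm{Lim}$ be the set of limit ordinals below $\omega_2$. A matrix on $\omega_2$ has the *averaging property* if the following holds. For every $\Gamma\subseteq\mathrm{Lim}$ of size $\omega_2$, every $\eta<\omega_2$ and every integer $N\ge1$, there are positive integers $m,n,k$ and distinct $\delta_1,\dots,\delta_{2k}\in\Gamma$ such that
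$$n\ge N2^m,\qquad k\ge N2^m\,n!,\tag{A0}$$
$$\Bigl\|\sum_{i=1}^{2k}(-1)^ie_{\delta_i+l}\Bigr\|\le1\qquad(l<n),\tag{A1}$$
$$\Bigl\|\sum_{i=1}^{2k}(-1)^ie_{\delta_i+n}-kz^me_\eta\Bigr\|\le1.\tag{A2}$$

**Proposition 8.** *In $V[G]$, the generic matrix has the averaging property.*

*Proof.* Fix $\eta$ and $N$, and let $p$ force that $\dot\Gamma\subseteq\mathrm{Lim}$ has size $\omega_2$. We may assume $\eta\in u_p$. It suffices to find $q\le p$ forcing the existence of the required witnesses.

For $\omega_2$ many limit ordinals $\delta>\eta$ there is $r_\delta\le p$ forcing $\delta\in\dot\Gamma$. By thinning out, we may assume that these conditions have a common rational constant $\theta<1$. We may also assume that there is $n_0$ with $\delta+l\notin u_{r_\delta}$ for all these $\delta$ and all $l\ge n_0$.

Choose $m$ with $\theta+2\cdot2^{-m}<1$. Then choose $n\ge n_0$ and $k$ satisfying (A0). Using Lemma 5 with $w=0$, extend each $r_\delta$ so that its domain contains $\delta+l$ for all $l<n$. Its constant is still $\theta$, and $\delta+n$ is still outside its domain. Put
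$$a_\delta=u_{r_\delta}\cup\{\delta+n\}.$$

Keep $\omega_2$ many $\delta$ for which the sets $a_\delta$ form a $\Delta$-system with root $R$. Then $\eta\in R$. After discarding at most $\omega_1$ indices, both $\delta$ and all of $a_\delta\setminus R$ lie above $\max R$. Since $\Lambda$ is countable, we may further assume that:

- the matrices $r_\delta$ agree on $R\times R$;
- for each $l<n$, the vector $e^{r_\delta}_{\delta+l}\restriction R$ does not depend on $\delta$.

By Lemma 4, choose distinct $\delta_1,\dots,\delta_{2k}$ such that the sets $a_{\delta_i}$ are pairwise good. Extend $r_{\delta_i}$ to $p_i$ by Lemma 5, with $\zeta=\delta_i+n$ and
$$w=\begin{cases}z^me^{r_{\delta_i}}_\eta&\text{if $i$ is even},\\ 0&\text{if $i$ is odd}.\end{cases}$$

The petals lie above $R$, so the $p_i$ are aligned over $R$. Let $q$ be their amalgamation from Lemma 6. It forces that every $\delta_i$ belongs to $\dot\Gamma$.

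Members of $V_{p_j}(R)$ vanish on the petal of $p_j$, again because that petal lies above $R$. So by (2), each column of each $p_i$ is extended to $q$ by zeros.

For $l<n$, the vector $\sum_i(-1)^ie^q_{\delta_i+l}$ vanishes on $R$, and on the petal of $p_i$ it equals $\pm e^{p_i}_{\delta_i+l}$. By (1) its norm is at most $1$. Also,
$$\sum_i(-1)^ie^q_{\delta_i+n}-kz^me^q_\eta=\sum_i(-1)^i\mathbf 1_{\{\delta_i+n\}},$$
which has norm $1$. By (4), $q$ forces (A1) and (A2). ∎

A poset has *precaliber $\omega_2$* if every $\omega_2$-sequence of conditions has a subsequence of length $\omega_2$ in which any finitely many terms have a common extension.

**Lemma 9.** *Every ccc forcing with precaliber $\omega_2$ preserves the averaging property.*

*Proof.* Fix $\eta$ and $N$, and let $s$ force that $\dot\Gamma\subseteq\mathrm{Lim}$ has size $\omega_2$. By precaliber $\omega_2$, there are a set $\Gamma'\subseteq\mathrm{Lim}$ of size $\omega_2$ and conditions $s_\delta\le s$ ($\delta\in\Gamma'$) such that $s_\delta$ forces $\delta\in\dot\Gamma$ and any finitely many $s_\delta$ have a common extension.

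Apply the averaging property to $\Gamma'$ to obtain $m,n,k$ and $\delta_1,\dots,\delta_{2k}$. The statements (A0)–(A2) are absolute. A common extension of the $s_{\delta_i}$ forces that all the $\delta_i$ belong to $\dot\Gamma$. ∎

**Proposition 10.** *For either choice of $\Lambda$, it is consistent with $\mathrm{MA}+\mathfrak c=\omega_2$ that there is a matrix on $\omega_2$ satisfying (1) and the averaging property.*

*Proof.* Start in $L$ and force with $\mathbb P_\Lambda$. This poset is ccc of size $\omega_2$, so $2^{\omega_1}=\omega_2$ in the extension. Now force $\mathrm{MA}+\mathfrak c=\omega_2$ by the usual finite support iteration of length $\omega_2$, in which each iterand is forced to be a ccc preorder on the set $\omega_1$.

The conditions given by finite partial functions from $\omega_2$ to $\omega_1$, with values read as check names, are dense in this iteration. By the $\Delta$-system lemma, any $\omega_2$-sequence of such functions has a subsequence of length $\omega_2$ whose terms agree on their common domains. The union of finitely many of these terms is a common extension. So the iteration has precaliber $\omega_2$, and Lemma 9 applies. ∎

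## 5. Proof of Theorem 1

Fix a matrix as in Proposition 10. The rest of the argument takes place in ZFC.

### The Banach space

Let $\Lambda=\mathbb Q$, and let $E$ be the closed real linear span of $\{e_\xi:\xi<\omega_2\}$ in $\ell_\infty(\omega_2)$. If $\xi<\xi'$, evaluation at $\xi'$ shows that $\|e_{\xi'}-e_\xi\|\ge1$. So $E$ has density $\omega_2$.

For $\delta\in\mathrm{Lim}$ put
$$y_\delta=\sum_{l<\omega}\frac{e_{\delta+l}}{l!}.$$
We use the estimate $\sum_{l>n}1/l!\le1/(n\cdot n!)$ for $n\ge1$. If $\delta<\delta'$, then $y_\delta(\delta'+2)=0$, while $y_{\delta'}(\delta'+2)\ge\frac12-\frac14$. So the $y_\delta$ are distinct.

Let $\Gamma\subseteq\mathrm{Lim}$ have size $\omega_2$. Fix $\eta$ and $N$, and take witnesses to the averaging property. By (A1), (A2) and (1),
$$\Bigl\|\sum_{i=1}^{2k}(-1)^iy_{\delta_i}-\frac{k}{2^m\,n!}\,e_\eta\Bigr\|\le\sum_{l\le n}\frac1{l!}+2k\sum_{l>n}\frac1{l!}\le3+\frac{2k}{n\cdot n!}.$$
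Multiply by $2^m n!/k$ and use (A0). The distance from $e_\eta$ to the span of $\{y_\delta:\delta\in\Gamma\}$ is then at most
$$\frac{3\cdot2^m\,n!}{k}+\frac{2\cdot2^m}{n}\le\frac5N.$$
Since $\eta$ and $N$ were arbitrary, that span is dense in $E$. Thus $\{y_\delta:\delta\in\mathrm{Lim}\}$ is overcomplete.

It follows that every hyperplane contains at most $\omega_1$ of the vectors $y_\delta$. Given $\omega_1$ hyperplanes, some $y_\delta$ therefore lies in none of them.

Let $K$ be the dual unit ball of $E$ with the weak\* topology. It is compact, and it is nonmetrizable because $E$ is nonseparable. If $Z\subseteq K$ and $|Z|\le\omega_1$, choose $y_\delta$ outside $\ker(\varphi-\psi)$ for all distinct $\varphi,\psi\in Z$. Evaluation at $y_\delta$ is continuous on $K$ and injective on $Z$. So $K$ has (S).

Finally, let $Q:E\to F$ be a bounded operator, where $F$ has density $\omega_1$. The space $F$ is a union of $\omega_1$ separable closed subspaces. One of them contains $Qy_\delta$ for $\omega_2$ many $\delta$, and hence contains $Q[E]$. So $Q$ has separable range and is not onto. This proves (b).

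### The zero-dimensional space

Let $\Lambda=\mathbb Z[z]$. Identify the power series ring $\mathbb Z[[z]]$ with $\mathbb Z^\omega$, carrying the product topology. The formula $|\sum a_lz^l|=\sum|a_l|2^{-l}$ defines a lower semicontinuous function $\mathbb Z[[z]]\to[0,\infty]$. Hence
$$H=\{a\in\mathbb Z[[z]]:|a|\le1\}$$
is a closed subset of $\prod_l\{-2^l,\dots,2^l\}$. So $H$ is compact, metrizable and zero-dimensional.

By (1), each row $x_\sigma=(e_\xi(\sigma))_{\xi<\omega_2}$ belongs to $H^{\omega_2}$. Let $X$ be the closure of $\{x_\sigma:\sigma<\omega_2\}$ in $H^{\omega_2}$.

For $\sigma\ne\xi$ we have $|e_\xi(\sigma)|<1$, so $e_\xi(\sigma)$ has constant term $0$. The clopen set
$$\{x:x(\xi)\text{ has constant term }1\}$$
therefore contains $x_\xi$ and no other row. Thus the rows are distinct isolated points of $X$. So $X$ is a zero-dimensional compactification of the discrete space of size $\omega_2$, and its weight is $\omega_2$.

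We claim that for distinct $x,y\in X$ the set
$$\Gamma_{x,y}=\{\delta\in\mathrm{Lim}:x(\delta+l)=y(\delta+l)\text{ for all }l<\omega\}$$
has size at most $\omega_1$.

Suppose not. Choose $\eta$ with $x(\eta)\ne y(\eta)$, and $N$ with $2/N<|x(\eta)-y(\eta)|$. Apply the averaging property to $\Gamma_{x,y}$. By (A2), every row $r$ satisfies
$$\Bigl|\sum_{i=1}^{2k}(-1)^ir(\delta_i+n)-kz^mr(\eta)\Bigr|\le1.$$
By lower semicontinuity this is a closed condition on $r$, so $x$ and $y$ satisfy it too. The alternating sums for $x$ and $y$ are equal, so subtracting gives
$$k2^{-m}|x(\eta)-y(\eta)|\le2.$$
Since $k2^{-m}\ge N$ by (A0), this contradicts the choice of $N$.

Given $Z\subseteq X$ with $|Z|\le\omega_1$, choose $\delta\in\mathrm{Lim}$ outside $\Gamma_{x,y}$ for all distinct $x,y\in Z$. The projection of $X$ to $H^{[\delta,\delta+\omega)}$ is injective on $Z$. Its target is compact, metrizable and zero-dimensional, and so embeds in $\mathbb R$. Hence $X$ has (S). This proves (a). ∎

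## 6. Proof of Theorem 3

Call an ordered pair $(a,b)$ of finite subsets of $\omega_2$ *strongly good* if it is good and:

- there is an increasing bijection $\pi:a\to b$ that fixes $a\cap b$ pointwise and satisfies $\pi(\xi)\ge\xi$ for all $\xi\in a$;
- $a\cap\min(\xi,\xi')\subseteq D\{\xi,\xi'\}$ for all $\xi\in a\setminus b$ and $\xi'\in b\setminus a$.

Brech and Koszmider [2, Definition 3.1 and Section 4] proved the consistency of the existence of a function $D$ for which every uncountable $\Delta$-system of finite subsets of $\omega_2$ contains a strongly good pair of distinct sets. Such a $D$ is a $\Delta$-function.

Fix such a $D$, let $\Lambda=\mathbb Q$, and force with $\mathbb P_{\mathbb Q}$ only. By Proposition 8 and the argument of Section 5, the dual ball $K$ of $E$ is nonmetrizable and has (S). We show that $K$ is hereditarily separable.

**Lemma 11.** *Let $k\ge2$, and let $p_0,\dots,p_k$ be aligned over $R$ with pairwise good domains. Assume:*

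*(i) for $1\le i\le k$ there is an increasing bijection $\pi_i:u_0\to u_i$ that fixes $R$ pointwise, carries the matrix $p_0$ to $p_i$, and satisfies $\pi_i\sigma>\sigma$ for $\sigma\in A_0$;*

*(ii) $A_0\cap\min(\xi,\xi')\subseteq D\{\xi,\xi'\}$ whenever $\xi$ and $\xi'$ lie in different petals.*

*Then there is a common extension $q$ of $p_0,\dots,p_k$ such that, for all $\xi\in u_0$ and all signs $s_i=\pm1$,*
$$\Bigl\|\sum_{i=1}^ks_i\bigl(e^q_{\pi_i\xi}-e^q_\xi\bigr)\Bigr\|\le2.\tag{5}$$

*Proof.* Put $t=1-1/k$. For $i\ge1$, modify the map $J_i$ of (2) on $A_0$ only, by setting
$$J_iw(\sigma)=t\,w(\pi_i\sigma)+(1-t)\,T_0(w\restriction R)(\sigma)\qquad(\sigma\in A_0).$$
Define $q$ from the maps $J_i$ as in Lemma 6.

By (i), the columns indexed by $R$ are unchanged, so $q$ is well defined. Every column still vanishes above its index, by (T1) and because $\pi_i\sigma>\sigma$. By (T2), each $J_i$ still preserves norms.

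We check (C) with constant $t+(1-t)\theta<1$. For $\sigma\notin A_0$, the proof of Lemma 6 applies unchanged, since it uses none of the modified entries.

Let $\sigma\in A_0$, let $S$ be $\sigma$-free, and let $v\in V_q(S)$. By (ii), $S\subseteq u_i$ for some $i$. If $i=0$, use (C) for $p_0$. Otherwise $v=J_iw$, where $w=v\restriction u_i$. Then $|w(\pi_i\sigma)|\le\|v\|_{>\sigma}$ by (i), and $|T_0(w\restriction R)(\sigma)|\le\theta\|v\|_{>\sigma}$ by (T2). So (C) holds, and $q$ extends every $p_i$.

To prove (5), put $d=e^{p_0}_\xi-T_0(e^{p_0}_\xi\restriction R)$, so that $\|d\|\le2$. The vector $e^q_{\pi_i\xi}-e^q_\xi$ vanishes outside $A_0\cup A_i$. For $\sigma\in A_0$, it takes the value $d(\sigma)$ at $\pi_i\sigma$ and the value $-d(\sigma)/k$ at $\sigma$. This gives (5). ∎

Suppose some $p$ forces that $K$ is not hereditarily separable. Then $p$ forces that there is a left-separated sequence $(\varphi_\alpha)_{\alpha<\omega_1}$ in $K$, that is, one in which no term lies in the closure of the earlier terms.

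The topology of $K$ is that of pointwise convergence on the vectors $e_\xi$. So in the extension there are finite sets $F_\beta\subseteq\omega_2$, functions $g_\beta:F_\beta\to\mathbb Q$ and rationals $\varepsilon_\beta>0$ such that
$$|\varphi_\beta(e_\xi)-g_\beta(\xi)|<\varepsilon_\beta\quad\text{for all }\xi\in F_\beta,\tag{6}$$
and, whenever $\alpha<\beta$,
$$|\varphi_\alpha(e_\xi)-g_\beta(\xi)|\ge2\varepsilon_\beta\quad\text{for some }\xi\in F_\beta.\tag{7}$$

In the ground model, choose $r_\beta\le p$ deciding $F_\beta$, $g_\beta$ and $\varepsilon_\beta$, with domain $a_\beta\supseteq F_\beta\cup\{\beta\}$. Pass to an uncountable $I\subseteq\omega_1$ such that:

- the conditions $r_\beta$ ($\beta\in I$) are aligned over some $R$, with nonempty petals;
- $\varepsilon_\beta=\varepsilon$ and $|F_\beta|=f$ do not depend on $\beta$;
- for $\alpha<\beta$ in $I$, there is an increasing bijection $a_\alpha\to a_\beta$ that fixes $R$ pointwise and carries $(r_\alpha,F_\alpha,g_\alpha)$ to $(r_\beta,F_\beta,g_\beta)$;
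- this bijection moves every point of the petal upward.

The last item can be arranged because every injective $\omega_1$-sequence of ordinals has an uncountable increasing subsequence. It implies that if $\alpha,\beta\in I$ are distinct and $(a_\alpha,a_\beta)$ is strongly good, then $\alpha<\beta$.

There is $\alpha\in I$ for which the set
$$I'=\{\beta\in I:\beta>\alpha\text{ and }(a_\alpha,a_\beta)\text{ is strongly good}\}$$
is uncountable. Otherwise we could recursively choose an uncountable subfamily with no strongly good pair of distinct sets.

Fix $k\ge2$ with $k>2f/\varepsilon$. By Lemma 4, choose distinct $\beta_1,\dots,\beta_k\in I'$ such that the sets $a_\alpha\cup a_{\beta_i}$ are pairwise good. Then the sets $a_{\beta_i}$ are pairwise good as well.

The conditions $p_0=r_\alpha$ and $p_i=r_{\beta_i}$ satisfy the hypotheses of Lemma 11. Indeed, when one of the two petals is $A_0$, (ii) follows from strong goodness. For two other petals, it follows from (G1) for the sets $a_\alpha\cup a_{\beta_i}$, whose root contains $A_0$.

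Let $q$ be given by Lemma 11, and work in an extension by a generic filter containing $q$. By (4) and (5), and since $\|\varphi_\alpha\|\le1$,
$$\sum_{i=1}^k\sum_{\xi\in F_\alpha}|\varphi_\alpha(e_{\pi_i\xi})-\varphi_\alpha(e_\xi)|\le2f<k\varepsilon.$$
So for some $i$ we have $|\varphi_\alpha(e_{\pi_i\xi})-\varphi_\alpha(e_\xi)|<\varepsilon$ for all $\xi\in F_\alpha$. Since $g_{\beta_i}(\pi_i\xi)=g_\alpha(\xi)$, (6) gives
$$|\varphi_\alpha(e_\zeta)-g_{\beta_i}(\zeta)|<2\varepsilon\quad\text{for all }\zeta\in F_{\beta_i}.$$
This contradicts (7), because $\alpha<\beta_i$. Hence $K$ is hereditarily separable. ∎

## 7. Remaining questions

Our examples are not first countable: in each of them, the rows of the matrix form an $\omega_2$-sequence converging to $0$. Two questions from [3] are thus among those not settled here. Must a first countable compact space with a small diagonal be metrizable? Must every infinite compact space with a small diagonal contain a nontrivial convergent sequence?
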